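\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\ray}{\mathfrak{r}}
\newcommand{\br}[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\ev}{ev}

\title[A Quantitative Clemens--Griffiths Theorem]
{Quantum Cohomology of Blowups and a Quantitative Clemens--Griffiths Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

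\begin{document}

\begin{abstract}
To a smooth projective threefold with $b_1=0$ and Picard number $\rho$ we attach
exactly $\rho$ curves, in such a way that blowing up a curve adds that curve to
the list. The construction combines Iritani's decomposition of the quantum
cohomology of a blowup with Mori's classification of extremal rays. As a
consequence, the intermediate Jacobian of a rational threefold has at most
$\rho$ irreducible factors. This bound is sharp, and it fails without
projectivity. We also bound the net number of contracted divisors of positive
genus in every dimension.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

How much does a variety remember about the blowups which produced it?
Gromov--Witten theory has turned out to remember a great deal. Acosta and
Shoemaker \cite{AS} recovered the genus zero theory of $[\CC^N/G]$ from that of
a blowup of positive discrepancy by asymptotic expansion. For a blowup along an
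arbitrary smooth center, Iritani \cite{I1} proved that quantum cohomology splits
into that of the base and copies of that of the center; the case of a point goes
back to Bayer \cite{Ba}. Katzarkov--Kontsevich--Pantev--Yu \cite{KKPY} obtained
obstructions to rationality by asking which summands can come from a center.

Here we ask instead how many summands can come from centers. The answer is an
inequality in classical birational geometry whose statement does not mention
Gromov--Witten theory. All varieties are defined over $\CC$.

\subsection{Counting contracted divisors}
\subsubsection{Threefolds}

Let $\varphi:X\dashrightarrow Y$ be a birational map of smooth projective
threefolds. Every prime divisor contracted by $\varphi$ is birational to
$C\times\PP^1$ for a unique smooth projective curve $C$. Write $e_C(\varphi)$
for the number of contracted divisors of this type, and $\rho$ for the Picard
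number. It is classical that
\[
\sum_C\big(e_C(\varphi)-e_C(\varphi^{-1})\big)=\rho(X)-\rho(Y).
\]
The method of Clemens and Griffiths \cite{CG} shows that each term on the left
depends only on $X$ and $Y$; see \cite{LaS,LiS}. The terms can have either sign,
however, so the identity does not limit their number or size. Our first theorem
does.

\begin{theorem}[see Theorem~\ref{t:list} and Corollary~\ref{c:maps}]\label{t:A}
To every smooth projective threefold $X$ with $b_1(X)=0$ one can attach an
unordered list of exactly $\rho(X)$ smooth projective curves, taken up to
isomorphism, so that blowing up a curve $C$ appends $C$ and blowing up a point
appends $\PP^1$. Consequently every birational map
$\varphi:X\dashrightarrow Y$ of such threefolds satisfies
\[
\sum_C\max\big(0,\ e_C(\varphi)-e_C(\varphi^{-1})\big)\le\rho(X).
\]
\end{theorem}

The intermediate Jacobian $J(X)$ of a rational threefold is a product of
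Jacobians of curves \cite{CG}. Our second theorem says how many curves are
needed.

\begin{theorem}[see Theorems~\ref{t:jac} and~\ref{t:moishezon}]\label{t:B}
If $X$ is a smooth projective rational threefold, then the principally polarized
abelian variety $J(X)$ has at most $\rho(X)$ irreducible factors. Equality
occurs for every value of $\rho(X)$. The bound is false for smooth Moishezon
threefolds bimeromorphic to $\PP^3$.
\end{theorem}

For comparison, Bernardara and Bolognesi \cite{BB} ask whether the derived
category of a rational threefold decomposes into derived categories of curves
and points. By a count of ranks, a positive answer would give the weaker bound
$\rho(X)+1$.

\subsubsection{Higher dimensions}

For a birational map $\varphi$ of smooth projective $n$-folds, let
$e_g(\varphi)$ be the number of contracted prime divisors whose smooth
projective models have $h^{n-2,0}=g$. Let $h(X)$ be the dimension of the space
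of rational Hodge classes on $X$, summed over all degrees.

\begin{theorem}[see Theorem~\ref{t:higher}]\label{t:C}
Let $n\ge3$. Every birational map $\varphi:X\dashrightarrow Y$ of smooth
projective $n$-folds satisfies
\[
\sum_{g\ge1}\max\big(0,\ e_g(\varphi)-e_g(\varphi^{-1})\big)\le\tfrac12h(X).
\]
\end{theorem}

\subsection{What are the curves?}

Let $X$ be a threefold with $b_1=0$, and let $U$ be big quantum multiplication
by the Euler class. Although $U$ depends on the quantum parameters, its
generalized eigenspaces in $H^3(X)$ do not. Some of them are spanned by a
lattice Hodge isometric to $H^1(C,\ZZ)$ for a curve $C$. These curves, padded
with copies of $\PP^1$, form the list of Theorem~\ref{t:A}.

The main point is that there are at most $\rho(X)$ eigenspaces. Each eigenvalue
of $U$ on $H^3(X)$ uses up at least two of the $2\rho(X)+2$ Hodge classes. It
therefore suffices to exhibit one eigenvalue which does not occur on $H^3(X)$.
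After blowing down as far as possible, we find one by specializing to an
extremal ray. For a Mori fibration the obstruction is a sign: the Hodge--Riemann
relations make the eigenvalues on $H^3(X)$ nonpositive, while the fiber supplies
a positive eigenvalue.

The use of the eigenspaces of $U$ over the locus of Hodge classes, together with
the action of the Hodge group, is due to \cite{KKPY}, where it leads to the
notion of a Hodge atom. Corollary~\ref{c:blocks} below is a form of their blowup
formula. The closest earlier work on integral structures is that of Gu\'er\'e
\cite{Gu}, who identifies the transcendental lattice of an atom of a rational
fourfold with that of a surface. Corollary~\ref{c:pieces} is a threefold
analogue. The differences $e_C(\varphi)-e_C(\varphi^{-1})$ are, up to sign, the
coefficients of the motivic invariant of Lin and Shinder \cite{LiS}.

These results apply the decomposition theorem and do not extend it. In
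particular we fall short of the general problem suggested by \cite{AS}, of
comparing Gromov--Witten theories across a contraction to a variety with
arbitrary singularities. The sharp bound is proved only for threefolds with
$b_1=0$, and we do not claim that Theorem~\ref{t:C} is optimal.

\section{An example}\label{s:example}

Let $V\subset\PP^5$ be a smooth intersection of two quadrics, with hyperplane
class $H$. It is rational, $\rho(V)=1$, and $c_1(V)=2H$. We go through the count
for $V$, using only the small quantum product.

\textbf{Step 1:} \emph{Find the eigenvalues on the Hodge classes.} By \cite{Be},
the even quantum cohomology is generated by $H$ subject to
$H^{\star4}=16qH^{\star2}$. The characteristic polynomial of $c_1\star$ on it is
$T^2(T^2-64q)$.

\textbf{Step 2:} \emph{Locate $H^3(V)$.} Only curves with $c_1\cdot d=1$ can
contribute to the action of $c_1\star$ on $H^3(V)$. There are none, so $H^3(V)$
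belongs to the eigenvalue $0$. If $x,y\in H^3(V)$ have nonzero intersection
number, then $x\star y$ is a nonzero nilpotent even class with the same
eigenvalue. This accounts for the double root.

\textbf{Step 3:} \emph{Count.} The eigenvalue $8\sqrt q$ does not occur on
$H^3(V)$. At most three Hodge classes remain, which leaves room for only one
eigenvalue on $H^3(V)$, even after deforming to the big quantum product. So the
list of $V$ has room for one curve. Indeed $J(V)$ is the Jacobian of a curve
$C_0$ of genus two \cite{Re}.

\begin{remark}
In Section~\ref{ss:moishezon} we modify $V$ so as to add a second factor to
$J(V)$ without changing $b_2$. The resulting threefold is smooth and compact,
but not projective.
\end{remark}

\section{Gromov--Witten theory}

We follow the conventions of \cite{I1}, with the parameter of the big quantum
product restricted to Hodge classes.

\subsection{Notation}

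Let $X$ be a smooth connected projective variety. Cohomology has complex
coefficients unless stated otherwise, and $(x,y)=\int_Xx\cup y$. Let
$\Hdg(X)\subset H^*(X)$ be the complex span of the rational Hodge classes.
Choose a basis $\phi_0=1,\phi_1,\dots$ of it with $\phi_i\in H^{2p_i}(X,\QQ)$,
and put
\[
t=\sum_it^i\phi_i,\qquad t'=\sum_{p_i\ge2}t^i\phi_i.
\]
Curve classes $d$ are taken modulo numerical equivalence. We write
$\br{\cdots}_d$ for the genus zero Gromov--Witten invariant, summed over the
homology classes lying over $d$. Set $\bQ^d=Q^de^{t\cdot d}$, where $t\cdot d$
involves only the $H^2$-component of $t$.

Give $Q^d$ degree $2c_1\cdot d$ and give $t^i$ degree $2-2p_i$. Let $R_X$ be the
ring of finite sums of homogeneous series
\[
f=\sum_{d\text{ effective}}\bQ^df_d,\qquad f_d\in\CC[t^0,t'].
\]
Fix a total order on curve classes which is compatible with addition and refines
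the degree against an ample class. Every nonzero $f$ then has a lowest term, so
$R_X$ is a domain. Let $\mathbb K_X$ be an algebraic closure of its fraction
field. The derivations $\partial_i=\partial/\partial t^i$ extend to
$\mathbb K_X$.

\begin{lemma}\label{l:constants}
An element of $\mathbb K_X$ killed by every $\partial_i$ lies in $\CC$.
\end{lemma}

\begin{proof}
The coefficients of its minimal polynomial are also killed by every
$\partial_i$, so it is enough to treat a nonzero quotient $f/g$ with
$f,g\in R_X$. Let $\bQ^df_d$ and $\bQ^{d'}g_{d'}$ be the lowest terms, and
consider the coefficient of $\bQ^{d+d'}$ in $g\partial_if-f\partial_ig=0$. The
indices with $p_i=1$ give $d=d'$. The other indices give $f_d=cg_d$ for some
$c\in\CC$. If $f-cg$ were nonzero, the same argument would show that its lowest
class is $d$, which is absurd.
\end{proof}

\subsection{Quantum cohomology}

The quantum product on $H^*(X)\otimes R_X$ is defined by
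\[
(x\star y,w)=(x\cup y,w)+\sum_{d\ne0}\sum_{m\ge0}\frac{\bQ^d}{m!}
\br{x,y,w,t',\dots,t'}_d,
\]
with $m$ copies of $t'$. It is associative and supercommutative, and
$(x\star y,w)=(x,y\star w)$. Put
\[
E=c_1(X)+\sum_i(1-p_i)t^i\phi_i,\qquad U_X=E\star.
\]

The \emph{Hodge group} $G$ is the smallest $\QQ$-subgroup of $GL(H^*(X,\QQ))$
whose real points contain the circle acting on $H^{p,q}$ with weight $p-q$. It
is connected and reductive, and its space of invariants is $\Hdg(X)$. Since
virtual classes are algebraic, $G$ preserves the pairing and the product $\star$
\cite[\S3]{I2}. Hence $U_X$ preserves $\Hdg(X)$ and the grading by $p-q$.

\begin{definition}
A \emph{block} of $X$ is a generalized eigenspace of $U_X$ on
$H^*(X)\otimes\mathbb K_X$.
\end{definition}

The blocks are mutually orthogonal $G$-stable ideals. The unit of a block is a
polynomial in $E$, so it lies in $\Hdg(X)\otimes\mathbb K_X$.

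\begin{lemma}\label{l:two}
If a block $B$ has dimension greater than one, then
$B\cap(\Hdg(X)\otimes\mathbb K_X)$ has dimension at least two.
\end{lemma}

\begin{proof}
Let $e$ be the unit of $B$ and let $N\ne B$ be its ideal of nilpotent elements.
The algebra $B/N$ is a product of copies of $\mathbb K_X$, so the connected
group $G$ acts trivially on it. The orthogonal complement $N^\perp\subset B$ is
dual to $B/N$. It is therefore a nonzero ideal consisting of $G$-invariants. If
the invariants of $B$ were spanned by $e$, then $\mathbb K_Xe=N^\perp$ would be
an ideal, and so $B=\mathbb K_Xe$.
\end{proof}

\subsection{The middle cohomology of a threefold}

Suppose now that $\dim X=3$ and $b_1(X)=0$. Then $H^3(X)$ is the whole of the
odd cohomology, so $U_X$ acts on $H^3(X)\otimes\mathbb K_X$.

\begin{lemma}\label{l:constant}
The projectors onto the generalized eigenspaces of $U_X$ on
$H^3(X)\otimes\mathbb K_X$ are constant, that is, they are endomorphisms of the
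complex vector space $H^3(X)$.
\end{lemma}

\begin{proof}
Write $U$ for the restriction of $U_X$, and let $x,y\in H^3(X)$. For $d\ne0$ the
invariant $\br{x,y,\phi_{i_1},\dots,\phi_{i_m}}_d$ vanishes unless
\begin{equation}\label{e:dim}
c_1\cdot d+\sum_{k=1}^m(1-p_{i_k})=1.
\end{equation}
By the divisor equation, the left side of \eqref{e:dim} is the factor produced
by inserting $E$. Therefore
\begin{equation}\label{e:U}
(Ux,y)=t^0(x,y)+\sum_{d\ne0}\sum_{m\ge0}\frac{\bQ^d}{m!}\br{x,y,t',\dots,t'}_d.
\end{equation}
Differentiating gives $\partial_iU=\phi_i\star$ on $H^3(X)$, and this operator
commutes with $U$.

A spectral projector $P$ is a polynomial in $U$ with coefficients in
$\mathbb K_X$. Thus $\partial_iP$ is a polynomial in $U$ and $\partial_iU$, and
it commutes with $P$. Differentiating $P^2=P$ now gives $(1-2P)\partial_iP=0$.
Since $1-2P$ is invertible, $\partial_iP=0$, and Lemma~\ref{l:constants}
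applies.
\end{proof}

\begin{definition}
The images in $H^3(X)$ of these projectors are the \emph{pieces} of $X$. Their
number is denoted by $w(X)$.
\end{definition}

The space $H^3(X)$ is the orthogonal direct sum of the pieces.

\section{Blowups}

Let $\pi:\tX\to X$ be the blowup of a smooth projective variety along a smooth
connected center $\iota:Z\hookrightarrow X$ of codimension $r\ge2$. Let
$\jmath:D\hookrightarrow\tX$ be the exceptional divisor and $\pi_D:D\to Z$ its
projection.

\subsection{The decomposition theorem}

Let $q$ be a variable of degree $2(r-1)$, let $\tilde t$ be the parameter on
$\Hdg(\tX)$, and let $Q$ be the Novikov variable of $X$. We work over the domain
\[
\cR=\CC[q^{\pm1/(2r-2)}][[Q,\tilde t\,]].
\]
The Novikov variables of $\tX$ and $Z$ are mapped to $\cR$ by
\[
Q_{\tX}^d\mapsto Q^{\pi_*d}q^{-D\cdot d},\qquad
Q_Z^d\mapsto Q^{\iota_*d}q^{-c_1(N_{Z/X})\cdot d/(r-1)}.
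\]
A superscript $\circ$ denotes restriction to $Q=\tilde t=0$. The following is
the part of Iritani's theorem that we need. It is obtained from
\cite[Theorem~5.18]{I1} and \cite[\S\S2--3]{I2} by setting $z=0$, restricting
the parameter to Hodge classes, and passing to numerical curve classes.

\begin{theorem}[Iritani]\label{t:iritani}
There are $\tau\in\Hdg(X)\otimes\cR$ and
$\varsigma_0,\dots,\varsigma_{r-2}\in\Hdg(Z)\otimes\cR$, all homogeneous of
degree two, and an isomorphism
\[
\Psi=(\Psi_X,\Psi_0,\dots,\Psi_{r-2}):H^*(\tX)\otimes\cR\longrightarrow
\big(H^*(X)\oplus H^*(Z)^{\oplus(r-1)}\big)\otimes\cR
\]
with the following properties.
\begin{enumerate}
\item $\Psi$ preserves the grading by $p-q$, and it intertwines $U_{\tX}$ with
$U_X(\tau)\oplus\bigoplus_jU_Z(\varsigma_j)$.
\item The Jacobian matrix of
$\tilde t\mapsto(\tau,\varsigma_0,\dots,\varsigma_{r-2})$ is invertible.
\item The $H^0$-component of $\tau^\circ$ is zero. The $H^0$-components of the
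$\varsigma_j^\circ$ are distinct nonzero multiples of $q^{1/(r-1)}$.
\item $\Psi_X$ is homogeneous of degree $0$, and each $\Psi_j$ is homogeneous of
degree $-r$. For $a\in H^*(X)$ and $b\in H^*(Z)$,
\[
\Psi_X^\circ(\pi^*a)=a+O(q^{-1}),\qquad
\Psi_X^\circ(\jmath_*\pi_D^*b)=O(q^{-1}).
\]
If $r=2$, there is a constant $c\ne0$ such that
\[
\Psi_0^\circ(\pi^*a)=O(q^{-1}),\qquad
\Psi_0^\circ(\jmath_*\pi_D^*b)=cb+O(q^{-1}).
\]
\end{enumerate}
\end{theorem}

We must check that no eigenvalues merge under the change of variables.

\begin{lemma}\label{l:inj}
The substitutions $R_{\tX}\to\cR$, $R_X\to\cR$ and $R_Z\to\cR$, given
respectively by $t=\tilde t$, $t=\tau$ and $t=\varsigma_j$, are well defined and
injective.
\end{lemma}

\begin{proof}
A curve class $d$ on $\tX$ is determined by $\pi_*d$ and $D\cdot d$. In a
homogeneous series, $\pi_*d$ and the monomial in $\tilde t$ determine
$D\cdot d$. This settles the first substitution.

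We treat the third; the second is the same. Fix an ample class $\omega$ on $X$.
Only finitely many effective classes $d$ on $Z$ have $\omega\cdot\iota_*d$ below
a given bound. The $H^2$-component of $\varsigma_j^\circ$ is constant by
homogeneity, so $e^{\varsigma_j\cdot d}\in\cR$. Hence the substitution is
defined.

Suppose that $f=\sum\bQ^df_d\ne0$ maps to zero, and put
$s=\varsigma_j|_{Q=0}$. Take the terms of least $\omega$-degree and set $Q=1$ in
this finite sum. We obtain a relation
\[
\sum_dq^{a_d}e^{s\cdot d}f_d(s)=0
\]
in which not all of the $f_d$ vanish. By Theorem~\ref{t:iritani}(2), the
components of $s-s^\circ$ are part of a system of formal coordinates over the
field $\CC(q^{1/(2r-2)})$. Distinct numerical classes $d$ give distinct linear
forms in these coordinates, and the exponentials of distinct linear forms are
linearly independent over the polynomial ring. This is a contradiction.
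\end{proof}

\subsection{Blocks and pieces of a blowup}

\begin{corollary}\label{c:blocks}
The blocks of $\tX$ are in bijection with the blocks of $X$ together with $r-1$
copies of the blocks of $Z$. The bijection preserves the dimension in each
degree $p-q$.
\end{corollary}

\begin{proof}
By Lemma~\ref{l:inj}, all blocks can be computed over an algebraic closure of
the fraction field of $\cR$. In view of Theorem~\ref{t:iritani}(1), we need only
show that no two of the operators $U_X(\tau)$, $U_Z(\varsigma_j)$ have a common
eigenvalue. At $Q=\tilde t=0$ they become cup products, and the only eigenvalue
of each is the $H^0$-component of its parameter. These components are distinct
by (3). So the resultant of any two of the characteristic polynomials is
nonzero.
\end{proof}

For a threefold we have the orthogonal decomposition
\begin{equation}\label{e:H3}
H^3(\tX,\ZZ)=\pi^*H^3(X,\ZZ)\oplus\jmath_*\pi_D^*H^1(Z,\ZZ).
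\end{equation}
Here $\jmath_*\pi_D^*$ has Hodge type $(1,1)$ and changes the sign of the
intersection form \cite[\S3]{CG}.

\begin{corollary}\label{c:pieces}
Let $X$ be a threefold with $b_1(X)=0$. The pieces of $\tX$ are the pullbacks of
the pieces of $X$, together with $\jmath_*\pi_D^*H^1(Z)$ if this space is
nonzero.
\end{corollary}

\begin{proof}
If $H^1(Z)\ne0$, then $Z$ is a curve of positive genus and $r=2$. Its quantum
product is the cup product, so $U_Z$ acts on $H^1(Z)$ as a scalar. By the
preceding proof, the spectral projectors on $H^3(X)\oplus H^1(Z)$ are the
projectors onto the pieces of $X$ and, when it is nonzero, onto $H^1(Z)$.

These projectors $P$ correspond bijectively to the projectors $\widetilde P$
onto the pieces of $\tX$, by the rule $\Psi\widetilde P=P\Psi$. Both $P$ and
$\widetilde P$ are constant, so $\Psi^\circ\widetilde P=P\Psi^\circ$. On odd
cohomology the entries of $\Psi^\circ$ have degree zero, and therefore do not
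involve $q$. Theorem~\ref{t:iritani}(4) then gives
\[
\Psi^\circ(\pi^*a+\jmath_*\pi_D^*b)=(a,cb),\qquad a\in H^3(X),\ b\in H^1(Z).
\]
Hence $\widetilde P=P$ under \eqref{e:H3}.
\end{proof}

\section{The bound for threefolds}

Throughout this section $X$ is a smooth projective threefold with $b_1(X)=0$.

\begin{theorem}\label{t:bound}
We have $w(X)\le\rho(X)$.
\end{theorem}

We first reduce the theorem to a statement about a single extremal ray, and then
check that statement for each type of ray.

\subsection{Specializing to an extremal ray}

Let $\ray$ be a $K_X$-negative extremal ray, with contraction $f:X\to X'$. By
Mori \cite[Theorems~3.3 and~3.5]{Mo}, one of the following holds.
\begin{itemize}
\item[(i)] $X'$ is a smooth projective threefold, and $f$ is the blowup of a
point or of a smooth curve.
\item[(ii)] $f$ contracts a divisor $S$ to a singular point. Either $S$ is a
smooth quadric surface or a quadric cone, with normal bundle $\cO(-1)$, or
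$S=\PP^2$ with normal bundle $\cO(-2)$. In each case $-K_X|_S=\cO(1)$.
\item[(iii)] $\dim X'<3$. The general fiber $F$ is $\PP^1$, a del Pezzo surface,
or a Fano threefold of Picard number one.
\end{itemize}

Define an endomorphism $U_\ray$ of $H^*(X)$ by
\begin{equation}\label{e:Ur}
(U_\ray x,y)=(c_1\cup x,y)+\sum_{0\ne d\in\ray}(c_1\cdot d)\br{x,y}_d.
\end{equation}
The term indexed by $d$ changes cohomological degree by $2-2c_1\cdot d$. In
particular the sum is finite.

\begin{lemma}\label{l:reduce}
If $U_\ray$ has an eigenvalue on $\Hdg(X)$ which is not an eigenvalue on
$H^3(X)$, then $w(X)\le\rho(X)$.
\end{lemma}

\begin{proof}
Consider the map $R_X\to\CC$ which sends $\sum\bQ^df_d$ to
$\sum_{d\in\ray}f_d(0)$. The latter sum is finite by homogeneity, and the map is
a ring homomorphism because $\ray$ is extremal. It takes $U_X$ to $U_\ray$.

Let $\chi$ and $\chi_3$ be the characteristic polynomials of $U_X$ on $\Hdg(X)$
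and on $H^3(X)$. Suppose that every root of $\chi$ is a root of $\chi_3$. Then
$\chi$ divides a power of $\chi_3$, and since $\chi$ is monic the division takes
place in $R_X[T]$. The divisibility then persists under specialization, contrary
to the hypothesis. So some block does not meet $H^3(X)\otimes\mathbb K_X$.

This block contains a nonzero Hodge class, namely its unit. Each of the $w(X)$
blocks which do meet $H^3(X)\otimes\mathbb K_X$ contains two independent Hodge
classes, by Lemma~\ref{l:two}. The Lefschetz $(1,1)$ theorem and the hard
Lefschetz theorem give $\dim\Hdg(X)=2\rho(X)+2$. Thus
$2w(X)+1\le2\rho(X)+2$.
\end{proof}

\subsection{The sign of the eigenvalues on $H^3$}

Only a class $\ell\in\ray$ with $c_1\cdot\ell=1$ can contribute to the action of
$U_\ray$ on $H^3(X)$. Suppose that there is such a class, and let $M$ be the
moduli space of unmarked genus zero stable maps of class $\ell$. Every curve in
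$\ray$ has positive anticanonical degree, so each of these maps is the
normalization of an irreducible rational curve. Hence $M$ is a projective
scheme, of virtual dimension one, and its universal curve $\mathcal U\to M$ is a
smooth $\PP^1$-fibration.

\begin{lemma}\label{l:sign}
The eigenvalues of $U_\ray$ on $H^3(X)$ are real and nonpositive.
\end{lemma}

\begin{proof}
We may assume that $\ell$ exists. Where $M$ has the expected dimension, its
virtual class is its fundamental class \cite{BF}. We can therefore write
$[M]^{vir}=\sum_\Gamma m_\Gamma[\Gamma]$, where each curve $\Gamma$ either has
$m_\Gamma>0$ or lies in a component of $M$ of dimension at least two.

For $x\in H^3(X)$, let $x_\Gamma\in H^1(\Gamma^\nu)$ be obtained by integrating
$\ev^*x$ along the fibers of the universal curve over the normalization
$\Gamma^\nu$. The map $x\mapsto x_\Gamma$ is real and has Hodge type $(-1,-1)$.
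Since virtual classes pull back under forgetful maps,
\begin{equation}\label{e:cyl}
(U_\ray x,y)=\br{x,y}_\ell
=\sum_\Gamma m_\Gamma\int_{\Gamma^\nu}x_\Gamma\cup y_\Gamma.
\end{equation}

We claim that $x_\Gamma=0$ if $\Gamma$ lies in a component $M'$ of dimension at
least two. The curves parametrized by $M'$ do not cover $X$, because a free
rational curve has anticanonical degree at least two. So they sweep out a
uniruled surface $\Sigma$. This surface is rational, since on an irrational
ruled surface the rational curves move in only one parameter. Thus $H^3$ of a
resolution $\widetilde\Sigma$ vanishes.

Let $\mathcal U'$ be the pullback of $\mathcal U$ to a resolution
$\widetilde M'$ of $M'$. After a sequence of smooth blowups of $\mathcal U'$,
the evaluation map factors through $\widetilde\Sigma$. Pullback along these
blowups is injective, so $\ev^*x=0$ on $\mathcal U'$. Some curve in
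$\widetilde M'$ dominates $\Gamma$, and the claim follows.

The operator $U_\ray$ is real and preserves the Hodge decomposition. By
\eqref{e:cyl} it vanishes on $H^{3,0}$. Let $x\in H^{2,1}$ be an eigenvector
with eigenvalue $\lambda$. Each $x_\Gamma$ is a holomorphic one-form, so
\eqref{e:cyl} and the claim give
\[
\lambda\sqrt{-1}\,(x,\bar x)
=\sum_\Gamma m_\Gamma\sqrt{-1}\int_{\Gamma^\nu}x_\Gamma\cup\overline{x_\Gamma}
\ \ge0.
\]
Since $b_1(X)=0$, the class $x$ is primitive, and the Hodge--Riemann relations
give $\sqrt{-1}\,(x,\bar x)<0$. Therefore $\lambda\le0$. The other two Hodge
summands are handled by conjugation.
\end{proof}

\subsection{Fibrations}

\begin{lemma}\label{l:fiber}
In case \textup{(iii)}, $U_\ray$ has a positive eigenvalue on $\Hdg(X)$.
\end{lemma}

\begin{proof}
Give $H^*(F)$ its small quantum product, with all Novikov variables equal to
one. The operator $c_1(F)\star$ has a positive eigenvalue. For $\PP^1$ this
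eigenvalue is $2$. In the other cases the spectral radius is a simple eigenvalue
on the even cohomology, and is therefore nonzero. This is part of
Conjecture~$\cO$, proved for del Pezzo surfaces in \cite{HKLY} and for Fano
threefolds of Picard number one in \cite{GZ}.

A curve has class in $\ray$ exactly when it lies in a fiber of $f$. Over the
open subset of $X'$ where $f$ is smooth, the stable maps occurring in
\eqref{e:Ur} therefore form the relative moduli space of stable maps to the
fibers. In genus zero the absolute and relative obstruction theories define the
same virtual class, because $H^1$ of the structure sheaf of the domain vanishes.
By base change for virtual classes \cite{BF}, and because $c_1(X)|_F=c_1(F)$, we
obtain
\[
(U_\ray x)|_F=c_1(F)\star(x|_F).
\]
Let $\chi$ be the characteristic polynomial of $U_\ray$ on $\Hdg(X)$.
Restricting the identity $\chi(U_\ray)1=0$ to $F$ shows that $\chi(c_1(F))=0$ in
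the quantum cohomology of $F$. So every eigenvalue of $c_1(F)\star$ is a root of
$\chi$.
\end{proof}

\subsection{Contractions to a singular point}

\begin{lemma}\label{l:point}
In case \textup{(ii)}, $U_\ray$ is zero on $H^3(X)$ and has nonzero trace on
$\Hdg(X)$.
\end{lemma}

\begin{proof}
All curves in $\ray$ lie in $S$, and $H^3(S)=0$. This proves the first
statement.

Only the class $\ell$ of a line in $S$ contributes to the trace. Its
contribution on $H^0$ and $H^6$ is zero by the fundamental class axiom. Write
$\ev_*[\mathcal U]^{vir}=m[S]$. By the divisor equation, the term of
\eqref{e:Ur} indexed by $\ell$ sends a divisor class $x$ to
$m(x\cdot\ell)[S]$. Its trace on the Hodge classes of degree two is thus
$m(S\cdot\ell)$, and by self-adjointness its trace in degree four is the same.
Since $S\cdot\ell<0$, it remains to show that $m\ne0$.

If $S$ is a quadric, smooth or not, then its lines cover it and form a family of
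pure dimension one. The virtual class is the fundamental class, so $m>0$.

If $S=\PP^2$, then $M$ is the dual plane, and the obstruction bundle has fiber
$H^1(L,\cO(-2))$ at a line $L$. The number $m$ is the degree of this bundle on a
pencil of lines. The universal line $u$ over the pencil is the blowup of $\PP^2$
at a point. If $h$ is the class of a line and $e$ is the exceptional curve, its
relative canonical class is $-h-e$. By duality,
\[
\big(R^1u_*\cO(-2h)\big)^\vee=u_*\cO(h-e)=\cO(1).
\]
Hence $m=-1$.
\end{proof}

\begin{remark}
The last case is the resolution of $[\CC^3/\ZZ_2]$ studied in \cite[\S2]{AS}.
The trace $2m(S\cdot\ell)=4$ agrees with the relation $H^3=4qH^2$ read off from
the Picard--Fuchs operator given there.
\end{remark}

\subsection{Proof of Theorem~\ref{t:bound}}

We use induction on $\rho(X)$. If $K_X$ is nef, then \eqref{e:dim} has no
solution with $d$ effective and all $p_{i_k}\ge2$. By \eqref{e:U}, $U_X$ acts on
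$H^3(X)$ as the scalar $t^0$, so $w(X)\le1\le\rho(X)$.

Otherwise choose a $K_X$-negative extremal ray. In case (i) we have $b_1(X')=0$,
and Corollary~\ref{c:pieces} gives
\[
w(X)\le w(X')+1\le\rho(X')+1=\rho(X).
\]
In case (ii) the hypothesis of Lemma~\ref{l:reduce} holds by
Lemma~\ref{l:point}. In case (iii) it holds by Lemmas~\ref{l:sign}
and~\ref{l:fiber}. \qed

\section{Birational maps and intermediate Jacobians}

We now deduce the theorems of the introduction. We use two general facts. First,
a birational map of smooth projective varieties is a composition of blowups and
blowdowns along smooth centers, with all intermediate varieties projective
\cite{AKMW}. Second, for any fixed birational type of divisor, the number
contracted by $\varphi$ minus the number contracted by $\varphi^{-1}$ is
additive under composition \cite[\S2.1]{LiS}.

\subsection{The curves of a threefold}

Let $X$ be a smooth projective threefold with $b_1(X)=0$, and put
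$\Lambda=H^3(X,\ZZ)/\text{torsion}$.

\begin{definition}
Let $C$ be a smooth projective curve of positive genus. A piece of $X$ is
\emph{of type $C$} if it is spanned by the image of a homomorphism
$H^1(C,\ZZ)\to\Lambda$ which has Hodge type $(1,1)$ and changes the sign of the
intersection form.
\end{definition}

The image of such a homomorphism is unimodular, so it is the full intersection
of the piece with $\Lambda$. By the Torelli theorem, the piece determines $C$ up
to isomorphism. Let $\cC(X)$ be the list consisting of one copy of $C$ for each
piece of type $C$, completed by copies of $\PP^1$ to length $\rho(X)$.

\begin{theorem}\label{t:list}
The list $\cC(X)$ is well defined. If $\tX$ is the blowup of $X$ along a smooth
connected curve $C$, then $\cC(\tX)$ is $\cC(X)$ with $C$ appended. If $\tX$ is
the blowup at a point, then $\cC(\tX)$ is $\cC(X)$ with $\PP^1$ appended.
\end{theorem}

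\begin{proof}
There are at most $\rho(X)$ pieces by Theorem~\ref{t:bound}, so the list can be
completed as required. By Corollary~\ref{c:pieces} and \eqref{e:H3}, a blowup
preserves each piece of $X$ together with its lattice, Hodge structure and
intersection form. It adds a piece of type $C$ if the center is a curve $C$ of
positive genus, and it adds no piece otherwise. In all cases $\rho$ increases by
one.
\end{proof}

Write $w_C(X)$ for the multiplicity of $C$ in $\cC(X)$, allowing $C=\PP^1$.

\begin{corollary}\label{c:maps}
Let $\varphi:X\dashrightarrow Y$ be a birational map of smooth projective
threefolds with $b_1=0$. Then
\[
e_C(\varphi)-e_C(\varphi^{-1})=w_C(X)-w_C(Y)
\]
for every curve $C$. The positive numbers among these have sum at most
$\rho(X)$.
\end{corollary}

\begin{proof}
Both sides are additive under composition, and they agree for a blowup by
Theorem~\ref{t:list}. For the last statement, note that $w_C(Y)\ge0$,
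$w_C(X)\ge0$ and $\sum_Cw_C(X)=\rho(X)$.
\end{proof}

If also $h^{3,0}(X)=0$, for instance if $X$ is rationally connected, then
$\Lambda$ defines the principally polarized abelian variety $J(X)$.

\begin{theorem}\label{t:jac}
Let $X$ be a smooth projective threefold with $h^{1,0}=h^{3,0}=0$, and write
$\cC(X)=(C_1,\dots,C_\rho)$ with $\rho=\rho(X)$. There is an isomorphism of
principally polarized abelian varieties
\[
J(X)\cong A(X)\times J(C_1)\times\dots\times J(C_\rho),
\]
in which $A(X)$ depends only on the birational class of $X$. If $X$ is rational,
then $J(X)$ has at most $\rho$ irreducible factors. For every $\rho\ge1$ there
is a rational $X$ for which it has exactly $\rho$.
\end{theorem}

\begin{proof}
The lattices of the pieces belonging to the irrational $C_i$ are mutually
orthogonal unimodular Hodge substructures of $\Lambda$. So they split off, and
we let $A(X)$ correspond to their orthogonal complement. By
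Corollary~\ref{c:pieces} and \eqref{e:H3}, this complement is unchanged by a
blowup. Thus $A(X)$ is a birational invariant.

If $X$ is rational, then $A(X)=A(\PP^3)=0$, and each $J(C_i)$ is zero or
irreducible. For equality, start from the threefold $V$ of
Section~\ref{s:example} and successively blow up $\rho-1$ smooth curves of
positive genus.
\end{proof}

\subsection{The role of projectivity}\label{ss:moishezon}

The following construction adapts a device which Koll\'ar \cite{Ko} used to
produce Moishezon threefolds with $b_2=1$. One blows up a curve lying on a ruled
surface, and then contracts the surface.

\begin{theorem}\label{t:moishezon}
There is a compact complex manifold $W$ bimeromorphic to $\PP^3$ such that
$b_2(W)=1$ and $J(W)$ is the product of the Jacobians of a curve of genus two
and a curve of genus three.
\end{theorem}

\begin{proof}
Let $S$ be a smooth hyperplane section of $V$. It is the blowup of $\PP^2$ at
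five points, and its normal bundle is $-K_S$. Write $h$ for the class of a line
and $e_1,\dots,e_5$ for the exceptional curves. The pencil $|h-e_5|$ makes $S$ a
conic bundle with four singular fibers $e_i+l_i$, where $l_i=h-e_i-e_5$ and
$1\le i\le4$.

Choose a smooth curve $C\in|{-K_S}+h|$. It is a plane quartic, so it has genus
three. In the blowup of $V$ along $C$, the strict transform of $S$ is isomorphic
to $S$ and has normal bundle $-K_S-C=-h$. The four disjoint curves $l_i$
therefore have normal bundle $\cO(-1)^{\oplus2}$. Flop them. This contracts them
in $S$, so $S$ becomes a $\PP^1$-bundle over $\PP^1$. Its normal bundle has
degree $-h\cdot(h-e_5)=-1$ on the fibers. By the Fujiki--Nakano criterion
\cite{FN}, it is the exceptional divisor of the blowup of a complex manifold $W$
along a smooth rational curve.

The first blowup raises $b_2$ by one, the flops preserve it, and the last
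contraction lowers it by one. All steps after the first are composed of blowups
and blowdowns along rational curves, which do not change $H^3$. Hence $b_2(W)=1$
and $J(W)\cong J(C_0)\times J(C)$.
\end{proof}

\subsection{Higher dimensions}

Let $X$ be any smooth projective variety of dimension $n\ge3$. For $g\ge1$, let
$w_g(X)$ be the number of blocks whose part of degree $p-q=n-2$ has dimension
$g$.

\begin{theorem}\label{t:higher}
We have $\sum_{g\ge1}w_g(X)\le h(X)/2$. For every birational map
$\varphi:X\dashrightarrow Y$ of smooth projective $n$-folds and every $g\ge1$,
\[
e_g(\varphi)-e_g(\varphi^{-1})=w_g(X)-w_g(Y).
\]
\end{theorem}

\begin{proof}
A block counted by some $w_g(X)$ contains its unit as well as a class of degree
$p-q=n-2\ne0$. The inequality thus follows from Lemma~\ref{l:two}.

It suffices to prove the equality for the blowup of a smooth connected center
$Z$. The exceptional divisor has the same $h^{n-2,0}$ as $Z$. Since
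$\dim Z\le n-2$, the part of $H^*(Z)$ of degree $p-q=n-2$ is $H^{n-2,0}(Z)$. If
this space is zero, both sides vanish by Corollary~\ref{c:blocks}.

Otherwise $r=2$ and $Z$ is not uniruled. For $d\ne0$, the evaluation maps from
the genus zero moduli spaces of $Z$ then have image of dimension less than
$n-2$. A holomorphic $(n-2)$-form $\Omega$ therefore pulls back to zero on a
resolution of any subvariety of these moduli spaces. Virtual classes are
algebraic cycles, so every invariant with $d\ne0$ and an insertion of $\Omega$
vanishes. It follows that $U_Z\Omega=E\cup\Omega=t^0\Omega$. Hence
$H^{n-2,0}(Z)$ lies in a single block of $Z$. By Corollary~\ref{c:blocks}, the
blowup raises $w_g$ by one for $g=h^{n-2,0}(Z)$ and leaves the other $w_g$
unchanged.
\end{proof}

Since all of the numbers $w_g$ are nonnegative, Theorem~\ref{t:C} follows.

\end{document}
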